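# The minimal genus of non-orientable Lagrangian surfaces in rational 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an adjunction inequality for non-orientable Lagrangian surfaces of arbitrary genus, and we construct surfaces that attain it. This determines which non-orientable surfaces embed as Lagrangians in each mod 2 class of $S^2\times S^2$ and of $\mathbb{CP}^2\# n\overline{\mathbb{CP}}{}^2$ with $n\le 9$, for every symplectic form. For larger $n$ it does so on an explicit region of the symplectic cone. In particular we solve Evans's minimal genus problem for $S^2\times S^2$.

## 1. Introduction

Lagrangian surfaces are closed, connected and embedded. The genus of $\#^h\mathbb{RP}^2$ is $h=2-\chi$. We identify homology with cohomology, and write $\omega$ both for a form and for its class.

Dai, Ho and Li [DHL] showed that every class $A\in H_2(X;\mathbb Z_2)$ of a symplectic 4-manifold contains a non-orientable Lagrangian. They asked for the minimal genus $\eta(A)=\eta(X,\omega,A)$. They studied rational $X$ with $\omega$ allowed to vary, and left the case of fixed $\omega$ open.

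Audin [Au] proved that $\chi(L)\equiv T^2 \pmod 4$ for every integral lift $T$ of $[L]$. The genus can always be raised by 4 [Gi, DHL]. So the genera that occur are $\eta,\eta+4,\eta+8,\dots$

### Previous results for fixed $\omega$

* If $c_1\cdot\omega>0$, then $\eta(0)=6$ (Givental [Gi], Shevchishin [Sh], Nemirovski [N]).
* Projective planes can be studied by rational blow-up [BLW]. Shevchishin and Smirnov [SS] showed that in a threefold blow-up of a ball, $E_1+E_2+E_3$ contains one exactly when the three areas satisfy the strict triangle inequalities.
* Klein bottles can be studied by Luttinger surgery [AE, DHN]. Let $S^2\times S^2$ have factors $B,F$ of areas $\lambda\ge1$ and $1$. Adaloglou and Evans [AE] proved that $B$ contains no Lagrangian Klein bottle if $\lambda\ge2$.
* Evans [E2, Problem J.3] asked for $\eta(B)$ as a function of $\lambda$, and whether it is bounded. Boundedness is stated as a conjecture in [E1]. Hicks and Mak [HM], improving on [E1], proved $\eta(B)\le 4\lfloor\lambda/2\rfloor+6$.

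To my knowledge, no obstruction depending on $\omega$ was known for surfaces of genus at least 3.

### Results

Put $\kappa=c_1\cdot\omega$.

**Theorem 1.** *Let $(X,\omega)$ be a rational symplectic 4-manifold with $\kappa>0$. Let $L$ be a non-orientable Lagrangian of genus $h$ with $[L]\ne0$ in $H_2(X;\mathbb Z_2)$. If $T$ is an integral lift of $[L]$ with $0\le\omega\cdot T\le2\kappa$, then*
$$h\ \ge\ T^2-2c_1\cdot T+6 .$$

**Theorem 2.** *In $S^2\times S^2$ with $\omega\cdot B=\lambda\ge1=\omega\cdot F$,*
$$\eta(B)=4\Big\lfloor\frac\lambda2\Big\rfloor+2,\qquad \eta(B+F)=4\Big\lfloor\frac{\lambda+1}2\Big\rfloor,\qquad \eta(F)=2 .$$

Now let $X_n=\mathbb{CP}^2\# n\overline{\mathbb{CP}}{}^2$, with $c_1=3H-\sum E_i$. Set $E_i=0$ and $m_i=0$ for $i>n$. A class $\omega=\nu H-\sum m_iE_i$ is *reduced* if
$$m_1\ge\dots\ge m_n>0,\qquad m_1+m_2+m_3\le\nu,\qquad m_1+m_2<\nu .$$
We use the following standard facts [LL, Mc, KK].

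* Every symplectic form on $X_n$ is diffeomorphic to one with Chern class $c_1$ and reduced class.
* Every reduced class of positive square is the class of such a form.
* On $X_n$ and on $S^2\times S^2$, cohomologous forms with the standard Chern class differ by a diffeomorphism acting trivially on homology.

So it suffices to treat reduced classes, and one form in each.

Let $A\neq0$. Let $a\le n+1$ be the least index with $A\cdot(H-E_a)$ odd, and let $J=\{i\ne a: A\cdot E_i\text{ is odd}\}$. The classes
$$S_j=jH-(j-1)E_a-\sum_{i\in J}E_i,\qquad j\equiv A\cdot H \pmod 2,$$
are lifts of $A$, and their areas increase with $j$. Let $k$ be the least such $j$ with $\omega\cdot S_j\ge0$. Define
$$h_*=|J|+3-2k .$$

**Theorem 3.** *Let $\omega$ be a symplectic form on $X_n$ in a reduced class, and let $A\ne0$.*

1. *If $n\le9$, then $\eta(A)=h_*$.*
2. *For any $n$, if $m_2+\dots+m_n\le2\nu$, then $\eta(A)=h_*$.*
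3. *For any $n$, if $\kappa>0$, then $\eta(A)\le h_*$. Equality holds if $h_*\ge2n-14$ or $A=w_2$.*

For example, suppose $\sum m_i\le\nu/2$. Then
$$\eta(E_1+\dots+E_n)=\begin{cases}n-2&\text{if } m_1<m_2+\dots+m_n,\\ n+2&\text{otherwise.}\end{cases}$$
The case $n=3$ is the triangle inequality of [SS].

For $n\ge10$, I do not determine $\eta$ outside the ranges in Theorem 3.

*Remark.* Taking $T=c_1$ in Theorem 1 gives $\eta(w_2)\ge5$ for every form on $X_8$, although Audin's congruence allows $\mathbb{RP}^2$. So Theorem 1.3 of the 2019 preprint [DHL] needs an exception for characteristic classes. We do not use that theorem.

**Method.** For the lower bound, a Donaldson hypersurface disjoint from $L$ records the class $\omega$ in the smooth topology of $X\setminus L$. A surgery then makes $L$ orientable, and a theorem of Strle applies. The surgery is the one Batson used for knots [Ba]. The resulting inequality is an indefinite analogue of one of Levine, Ruberman and Strle [LRS].

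For the upper bound, we follow the ray $\omega-tc_1$. A Lagrangian is created where a sphere class has zero area, and inflation along an anticanonical torus carries it back to $\omega$.

## 2. Proof of Theorem 1

We use three published results.

**Auroux–Gayet–Mohsen** [AGM, Do]. If $\omega$ is a rational class and $L$ is a closed Lagrangian, then some positive multiple of $\omega$ is represented by a connected symplectic surface disjoint from $L$.

**Strle** [St, Theorem B]. Let $Z$ be a closed, connected, oriented smooth 4-manifold with $b_1=0$ and $b^+=2$. Let $\Sigma_1,\Sigma_2$ be disjoint connected oriented surfaces of positive square. If $c$ is characteristic and $c^2>\sigma(Z)$, then $\chi(\Sigma_i)+\Sigma_i^2\le|c\cdot\Sigma_i|$ for at least one $i$.

**Real blow-up** [R]. A small blow-up centred on $L$ replaces $L$ by a Lagrangian $L\#\mathbb{RP}^2$ in the class $[L]+E$.

*Step 1: reductions.* Both $T$ and $2c_1-T$ are nonzero, because $[L]\ne0$. Their areas are nonnegative, and at most one is zero. Since $H^2(L;\mathbb R)=0$, every class in $H^2(X;\mathbb R)$ has a representative vanishing on $L$. So we may perturb $\omega$, keeping $L$ Lagrangian, until both areas are positive.

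Put $c=c_1-T$. Then
$$c\equiv w_2+[L]\pmod 2,\qquad |c\cdot\omega|<c_1\cdot\omega. \tag{1}$$
Since $c_1^2=\sigma(X)+8$, the theorem is equivalent to
$$c^2-\sigma(X)\le h+2. \tag{2}$$

A small real blow-up, with $c$ pulled back, preserves (1) and adds 1 to both sides of (2). So we may assume $h=2g+1\ge3$. After another perturbation, $\omega$ is rational. Let $C\subset X\setminus L$ be the surface given by [AGM]. Then $C^2>0$, and by the adjunction formula and (1),
$$\chi(C)+C^2=c_1\cdot C>|c\cdot C|. \tag{3}$$

*Step 2: surgery.* Choose a one-sided circle $\gamma\subset L$ with orientable complement. Let $U$ be a tubular neighbourhood of $\gamma$ in $X$ that misses $C$ and meets $L$ in a Möbius band $M$.

Take a standard $\mathbb{RP}^2\subset S^4$ with normal Euler number $+2$. Let $(U',M')$ be the corresponding neighbourhood of $\mathbb{RP}^1$. Both pairs are modelled on an orientable rank 3 bundle over a circle with a non-orientable line subbundle. This model has an orientation-reversing automorphism, so there is an orientation-reversing diffeomorphism $(U,M)\to(U',M')$. Use it to glue
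$$Z=(X\setminus U)\cup(S^4\setminus U'),\qquad \Sigma=(L\setminus M)\cup(\mathbb{RP}^2\setminus M').$$

Since $S^4\setminus U'\cong D^2\times S^2$, the manifold $Z$ is obtained from $X$ by surgery on $\gamma$. It is simply connected, with $\sigma(Z)=\sigma(X)$ and $b^+(Z)=2$.

The surface $\Sigma$ is orientable of genus $g$ and is disjoint from $C$. Normal Euler numbers add under the gluing, as one sees from normal fields that are nowhere zero over $M\cong M'$ and agree there. The normal Euler number of a Lagrangian is $-\chi(L)=h-2$. Hence
$$\Sigma^2=h,\qquad \chi(\Sigma)+\Sigma^2=3. \tag{4}$$

*Step 3: a characteristic class.* Let $s=[\mathrm{pt}\times S^2]\in H_2(Z)$. Since $H_1(X\setminus U)=0$, the exact sequence of $(Z,X\setminus U)$ shows that $s$ is primitive and that $H_2(X\setminus U)$ has image $s^\perp$. The class $s$ is represented in $\partial U$ by a sphere that bounds in $X$. Also $s\cdot\Sigma=\pm2$, because $\partial M$ winds twice around $\gamma$.

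Lift $c$ to $c_0\in H_2(X\setminus U)$, and put $c'=c_0+[\Sigma]\in H_2(Z)$. For $z\in H_2(X\setminus U)$, (1) gives
$$c'\cdot z\equiv c\cdot z+[L]\cdot z\equiv z^2\pmod 2 .$$
So $c'$ is congruent to $w_2(Z)$ or to $w_2(Z)+s$. After adding $s$ to $c_0$ if necessary, $c'$ is characteristic.

Then $p=c'\cdot\Sigma$ is odd. Adding $2s$ to $c_0$ changes $p$ by $\pm4$, so we may assume $p=\pm1$. Now
$$c'\cdot C=c\cdot C,\qquad c'^2=c^2+2p-\Sigma^2\ge c^2-h-2 .$$
By (3) and (4), Strle's inequality fails for both $C$ and $\Sigma$. Therefore $c'^2\le\sigma(Z)$, which gives (2). ∎

## 3. The lower bounds in Theorems 2 and 3

We first fix notation for the rest of the paper.

On $X_n$, put $T=S_k$ and $S=S_{k-2}$.

On $S^2\times S^2$, let $\Phi=F$ if $A\cdot F$ is odd, and $\Phi=B$ otherwise. Among the lifts of $A$ whose pairing with $\Phi$ is 1, let $T$ be the one of least nonnegative area. Put $S=T-2\Phi$ and $h_*=2-T^2$. This gives the three values in Theorem 2.

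In all cases put $\chi_*=2-h_*$. Then $\omega\cdot S<0$ and $\chi_*\equiv T^2\pmod 4$.

Every reduced class is a nonnegative combination of
$$H,\quad H-E_1,\quad 2H-E_1-E_2,\quad 3H-E_1-\dots-E_j\ \ (3\le j\le n). \tag{5}$$
It follows that $\kappa>0$ for all symplectic forms when $n\le9$. Clearly $\kappa>0$ also in part 2 of Theorem 3. A reduced class with $\kappa>0$ pairs positively with each class in (5), so it has positive square and is symplectic.

From now on we assume $\kappa>0$. Write $b(T)=T^2-2c_1\cdot T+6$.

We have $a=n+1$ exactly when $A=w_2$ on $X_n$. In that case $k\in\{1,3\}$, so $T$ is $H-\sum E_i$ or $c_1$. For both, $b(T)=h_*$ and $0\le\omega\cdot T\le\kappa$. So Theorem 1 gives $\eta\ge h_*$.

In all other cases $c_1\cdot T=T^2+2$, and so $b(T)=2-T^2=h_*$. It remains to check the area condition.

**The manifold $S^2\times S^2$.** Here $\omega\cdot T<2\,\omega\cdot\Phi\le2\kappa$.

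**The case $m_2+\dots+m_n\le2\nu$.** With $F=H-E_1$, the hypothesis says $\omega\cdot F\le\kappa$. If $a=1$, then $\omega\cdot T<2\,\omega\cdot F\le 2\kappa$.

Suppose $2\le a\le n$. Then $1\in J$ exactly when $k$ is odd. For $k$ even, $\omega\cdot S_2\ge0$. For $k$ odd, $\omega\cdot S_3\ge\kappa-m_a>0$. So $k\le3$.

* If $k\le1$, then $\omega\cdot T\le\max(m_a,\nu-m_1)\le\kappa$.
* If $k\in\{2,3\}$, then $T\cdot F=2$, so $b(T-2jF)=b(T)$ for all $j$. One of these lifts has area in $[0,2\,\omega\cdot F)$, and we apply Theorem 1 to it.

**The case $h_*\ge2n-14$, and the case $n\le9$.** If $h_*\le4$, Audin's congruence already gives $\eta\ge h_*$. So in both cases we may assume $h_*\ge\max(5,2n-14)$. Then $k\le3$, since $k\ge4$ would give $h_*\le n-6$.

Write $2c_1-T=dH-\sum v_iE_i$. Here $d=6-k$, $v_a=3-k$, and the other $v_i$ are 1 or 2. So $0\le v_i\le d$. Moreover
$$3d-\sum v_i=c_1\cdot(2c_1-T)=h_*+14-2n\ge0 .$$
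Hence $\sum v_im_i\le d(m_1+m_2+m_3)\le d\nu$. This says $\omega\cdot T\le2\kappa$.

This proves all the lower bounds.

## 4. Constructions

"Symplectic class" will mean the class of a symplectic form with the standard Chern class.

**Definition.** A class $\Omega$ *realizes* $(A,\chi)$ if some symplectic form in the class $\Omega$, with Chern class $c_1$, admits:

* a Lagrangian $L$, possibly orientable, with $[L]=A$ and $\chi(L)=\chi$;
* a symplectic torus $D$ in the class $c_1$ that meets $L$ cleanly in exactly one circle, which is non-separating in $D$.

### 4.1 Standard tools

**Blow-down.** We may blow down a symplectic $(-1)$-sphere disjoint from $L$. A symplectic surface meeting it once, transversely and positively, descends to a symplectic surface.

**Sum** [Go]. Two symplectic 4-manifolds can be summed along symplectic spheres of equal area and opposite square. The forms change only in arbitrarily small neighbourhoods of the spheres. Symplectic surfaces meeting the two spheres transversely and positively, in equally many points, glue to a symplectic surface.

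**Joining.** Let $L_1,L_2$ be disjoint Lagrangians. A Hamiltonian finger move along an arc creates two transverse intersection points. Lagrangian surgery [P] at both gives a Lagrangian in the class $[L_1]+[L_2]$ with Euler characteristic $\chi(L_1)+\chi(L_2)-4$. This takes place near the arc, so it can be done away from a given symplectic surface.

**Kähler classes.** Suppose a complex rational surface has an *anticanonical cycle*: two smooth rational curves that meet transversely in two points and whose sum is anticanonical. By adjunction, every other negative curve is a $(-1)$-curve, or a $(-2)$-curve disjoint from the cycle. The hyperplanes orthogonal to negative curves are therefore locally finite in the positive cone. The Nakai–Moishezon criterion gives:

> **(K)** Suppose $\Omega$ lies in the positive cone, vanishes on disjoint negative curves $Z_i$, and is positive on all other negative curves. Then $\Omega-\delta\sum Z_i$ is Kähler for small $\delta>0$.

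**The quadric.** Let $Q=\mathbb{CP}^1\times\mathbb{CP}^1$ with the real structure $(z,w)\mapsto(\bar w,\bar z)$. Its real locus is a sphere in the class $B-F$. The curves $\Gamma=\{z=w\}$ and $\Delta=\{zw=-1\}$ form a real anticanonical cycle. The curve $\Delta$ has no real points. The real circle of $\Gamma$ separates the two points of $\Gamma\cap\Delta$.

### 4.2 Moving in the direction of $c_1$

In the next two lemmas, $X'$ is the blow-up of $X$ at $l\ge0$ points, with exceptional classes $e_1,\dots,e_l$. We fix $0\le r\le l$ and $t>0$, and we assume that
$$\Omega'=\Omega+t\,c_1(X')\quad\text{satisfies}\quad \Omega'\cdot c_1(X')>0 .$$

**Lemma 4.** *If $\Omega$ realizes $(A,\chi)$, then $\Omega'$ realizes $(A+e_1+\dots+e_r,\ \chi-r)$. Also, $\Omega$ realizes $(0,0)$.*

*Proof.* This is inflation [Mc, LU], carried out relative to $L$. Let $\gamma=L\cap D$, and let $\pi:N\to D$ be the symplectic normal bundle. Along $\gamma$ we have $TL\subset (T\gamma)^\omega=T\gamma\oplus N$. So $TL=T\gamma\oplus\ell$ for a real line bundle $\ell\subset N|_\gamma$.

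Choose a compatible Hermitian structure on $N$, and let $\rho(w)$ be the area of the fibre disc of radius $|w|$. Let $\beta$ be any 2-form on $D$ with integral $D^2$. Choose a connection form $\alpha$, of period 1 on the fibre circles, with $d\alpha=-\pi^*\beta$.

Since $\gamma$ is non-separating, every 1-form on $\gamma$ extends to a closed form on $D$. So we may arrange that $\ell$ is parallel. The total space of $\ell$ is then Lagrangian for
$$\omega_0=\pi^*\omega_D+d(\rho\alpha).$$

Near $D$, the triple $(X,\omega,L)$ is isomorphic to $(N,\omega_0,\ell)$. Indeed, the exponential map of a metric making $L$ totally geodesic takes $\ell$ to $L$. The two forms agree along $D$ and vanish on $\ell$. The radial primitive of their difference also vanishes on $\ell$, so Moser's isotopy preserves $\ell$.

Suppose this model is valid for $\rho\le\varepsilon$. Choose $f$ with $f'>0$, equal to $\rho-s$ near $0$ and to $\rho$ near $\varepsilon$. Consider
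$$\omega_s=\pi^*\omega_D+d(f(\rho)\alpha)=\pi^*\omega_D-f\,\pi^*\beta+f'\,d\rho\wedge\alpha .$$
This form extends smoothly over $D$, vanishes on $L$, and defines a global form in the class $\Omega+sc_1$. Both the form and its restriction to $D$ are symplectic, provided $\omega_D+s\beta>0$.

First take $\beta=0$ near $\gamma$ and $s$ small. Near a point of $\gamma$, the triple $(X,L,D)$ is then symplectically $(\mathbb C^2,\mathbb R^2,\mathbb C\times0)$, on a chart whose size is independent of $s$. Blow up $l$ disjoint balls of capacity $s$ centred on $D$, with $r$ of them centred on $\gamma$ and the others disjoint from $L$. The real locus and the proper transform of $D$ show that $\Omega+sc_1(X')$ realizes $(A+e_1+\dots+e_r,\chi-r)$.

Now inflate on $X'$ by $t-s$, taking $\beta$ to be a constant multiple of $\omega_D$. The positivity condition is then exactly $\Omega'\cdot c_1(X')>0$.

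For the last claim, forget $L$ and take a connection that is trivial near $\gamma$. A neighbourhood of $\gamma$ is then the product of an annulus in $D$ and a disc. The product of $\gamma$ with a small circle through the centre of the disc is the required null-homologous torus. ∎

### 4.3 Creating a Lagrangian

Call a class *admissible* if it is one of the following:

* a section class, meaning a class $S_j$ with $a\le n$ on $X_n$, or a class $B+jF$ or $F+jB$ on $S^2\times S^2$;
* a class $H-\sum_{i\in I}E_i$.

An admissible class of square $-1$ is exceptional.

Let $S$ be admissible with $S^2\le-2$. Then $X$ has a complex structure with an anticanonical cycle $S+D'$ in which every other negative curve is a $(-1)$-curve. To construct it:

* For a section class, start from the Hirzebruch surface with negative section $S$ and a smooth curve in $|c_1-S|$. Blow up very general points of that curve. The exceptional curves correspond to the fibre components of $X$ orthogonal to $S$.
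* For $H-\sum_{i\in I}E_i$, blow up very general points of a line and a conic.

A further $(-2)$-curve would restrict to the trivial line bundle on the cycle, whose $\mathrm{Pic}^0$ is $\mathbb C^*$. The points are very general, so its class would have coefficient zero at each of them. But before blowing up, no nonzero class is orthogonal to both components. So there is no such curve.

**Lemma 5.** *Let $\Omega$ be a symplectic class on $X$ with $\Omega\cdot c_1>0$. Let $S$ be admissible with $\Omega\cdot S=0$. Then $\Omega'$ realizes $(S+e_1+\dots+e_r,\ S^2+4-r)$.*

*Proof.* The class $S$ has negative square and is not exceptional. So $u=-S^2-2\ge0$, and $c_1\cdot S=-u$.

Take the complex structure above. Since $\Omega\cdot D'=\Omega\cdot c_1>0$, (K) shows that $\Omega-yS$ is Kähler for some $y>0$. Blow up $l-r$ points of $D'\setminus S$, and call the result $W$. For small $s>0$, the class $\Omega-yS+sc_1(W)$ is Kähler on $W$. It gives $S$ the area $(u+2)y-us$.

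Next give both factors of $Q$ the area $y$, and blow up $u+r$ real points of $\Gamma$ with size $s$. Call the exceptional classes $\hat e_1,\dots,\hat e_u,e_1,\dots,e_r$. By averaging, choose the Kähler form to be anti-invariant under the real structure. The real locus $L$ is then Lagrangian, with $\chi(L)=2-u-r$.

The proper transforms $F-\hat e_i$ of the fibres through the first $u$ points are disjoint $(-1)$-curves of area $y-s$. Each fibre has only one real point, and its tangent line there is not real. So these curves miss $L$. They also miss the proper transform of $\Gamma$, and each meets $\Delta$ once.

Blow them down to obtain $Y$. The curve $\Delta$ becomes a sphere $V$ of square $u+2$ and area $2y+u(y-s)=(u+2)y-us$.

Sum $W$ and $Y$ along $S$ and $V$. The spheres $D'$ and $\Gamma$ glue to a torus $D$, which meets $L$ cleanly in one non-separating circle.

The complement of a neighbourhood of $V$ in $Y$ is the disc bundle of Euler number $-u-2$, blown up $r$ times. Its zero section has class $B-F-\sum\hat e_i$. So the sum is diffeomorphic to $X'$, with this class corresponding to $S$. In particular $[L]=S+e_1+\dots+e_r$.

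The zero section has area $-us$ and Chern number $-u$, and each $e_i$ has area $s$. Areas and Chern numbers on $S^\perp\subset H_2(W)$ are unchanged. These classes span $H_2(X';\mathbb Q)$. So the Chern class is standard, and the symplectic class is $\Omega+sc_1(X')$. Evaluating on the same classes gives $[D]=c_1(X')$, because $S+D'$ and $V+\Gamma$ are anticanonical.

Finally, Lemma 4 increases $s$ to $t$. ∎

### 4.4 Two further constructions

The induction in Section 5 needs two more starting points. They arise when several exceptional spheres shrink at once, or when the ray $\omega-tc_1$ ends at a class of square zero.

**Lemma 6.** *Let $X$ be the blow-up of a rational surface $\hat X$ at $r\ge2$ points, with exceptional classes $e_1,\dots,e_r$. Let $\Theta$ be a class in the closed positive cone of $\hat X$ that is nonnegative on $c_1$ and on all exceptional classes. Let $\Omega=\Theta+\mu c_1(X)$, with $\mu>0$ and $\Omega\cdot c_1>0$. Then $\Omega$ realizes $(e_1+\dots+e_r,\ 4-r)$.*

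*Proof.* Note that $\Omega^2=\Theta^2+\mu\,\Theta\cdot c_1+\mu\,\Omega\cdot c_1>0$.

Give $\hat X$ a complex structure with an irreducible nodal anticanonical curve $N$ such that $\mathrm{Pic}\,\hat X\to\mathrm{Pic}\,N$ is injective. For this, blow up very general points of a nodal cubic, or take a very general nodal $(2,2)$-curve on the quadric. There are then no $(-2)$-curves, so $\Theta$ is nef.

Write $r=2p+2$ or $r=2p+3$. Construct a surface $W$ as follows, writing $N'$ for the proper transform of $N$.

* Blow up the node of $N$.
* Blow up very general points of the exceptional curve: one if $r$ is even, and three if $r$ is odd. This gives a curve $V$ of square $-2$ or $-4$.
* Blow up $p$ very general points of $N'$ twice each, the second time again on $N'$. This gives $(-2)$-curves $R_1,\dots,R_p$ disjoint from the anticanonical cycle $N'+V$.

There are no other $(-2)$-curves disjoint from the cycle. Indeed, let $R$ be one. Very general position and $R\cdot V=0$ imply that, modulo the $R_i$, its class is pulled back from $\hat X$. That class is trivial on $N$, hence zero. So $R$ is one of the $R_i$.

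Put $\tau=1$ for $r$ even and $\tau=\frac12$ for $r$ odd. The class $N'+\tau V$ is orthogonal to $V$ and to the $R_i$, and its square is $c_1(X)^2$. Hence $\tilde\Omega=\Theta+\mu(N'+\tau V)$ vanishes on $V$ and the $R_i$, and
$$\tilde\Omega^2=\Omega^2>0,\qquad\tilde\Omega\cdot N'=\Omega\cdot c_1>0 .$$
On every remaining negative curve it is at least $\mu/2$. By (K), $\tilde\Omega-\delta(V+\sum R_i)$ is Kähler for small $\delta>0$.

Sum along each $R_i$ with a suitably scaled copy of $(Q,\Delta)$. This does not change the smooth manifold, and it produces a Lagrangian sphere in the class $R_i$.

If $r$ is even, do the same along $V$, gluing $N'$ to $\Gamma$. If $r$ is odd, sum along $V$ with $\mathbb{CP}^2$ along a real conic without real points, as in [BLW, SS], gluing $N'$ to a real line. In each case we obtain a torus $D$, and a Lagrangian sphere or projective plane meeting $D$ cleanly in one non-separating circle.

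For $r$ odd, the last sum takes place in a summand $B^4\#4\overline{\mathbb{CP}}{}^2$ and turns it into $B^4\#3\overline{\mathbb{CP}}{}^2$. To see this, move one blow-up of $V$ to the conic. This does not change the smooth sum [Go, Lemma 5.1], and it makes the conic a section of a sphere bundle.

On the new summand, $c_1$ is characteristic of square $-3$, so it is standard after a choice of signs. By Audin's congruence, the projective plane represents the sum of the three exceptional classes.

In both cases the resulting manifold is $X$. Its rational homology is spanned by the Lagrangian spheres and by the orthogonal complement of $V$ and the $R_i$ in $H_2(W)$. Evaluating on these shows that the symplectic class is $\Omega$ and that $[D]=c_1$.

The $p+1$ disjoint Lagrangians have total class $e_1+\dots+e_r$. Joining them away from $D$ gives Euler characteristic $2-2p$ or $1-2p$, which is $4-r$. ∎

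**Lemma 7.** *Let $F$ be the class $H-E_1$ on $X_n$ with $n\geq 1$, or a factor of $S^2\times S^2$.*

1. *If $t,\mu>0$ and $(tF+\mu c_1)\cdot c_1>0$, then $tF+\mu c_1$ realizes $(F,0)$. On $X_n$ it also realizes $(E_i,-1)$ and $(F-E_i,-1)$ for $2\le i\le n$.*
2. *On $S^2\times S^2$, the class $c_1$ realizes $(F,0)$. On $X_n$ with $n\le4$, it realizes $(H,1)$, each $(H-E_i,0)$, and $(e,-1)$ for each exceptional class $e$.*

*Proof.* Take a smooth real plane cubic with connected real locus. That circle is non-separating in the cubic. Blow up $j\in\{0,1,2\}$ real points and $p$ conjugate pairs of points of the cubic, in general position. The real locus of the blow-up has class $H+E_1+\dots+E_j$ and Euler characteristic $1-j$. It is Lagrangian for an averaged form in any anti-invariant Kähler class.

For part 1, take $j\in\{1,2\}$ and $p$ large. The class $c_1$ is positive on all fibre components of the ruling $F$. So $tF+sc_1$ is Kähler for small $s>0$. Non-real fibres miss the real locus, so we may blow down one component of any non-real reducible fibre.

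* Contracting the surplus $E_i$ gives $(X_n,F)$ when $j=1$, and $(X_n,F-E_2)$ when $j=2$.
* Contracting one $F-E_i$ in place of $E_i$ gives $(S^2\times S^2,F)$ when $j=1$ and no reducible fibre remains. It gives $(X_n,E_2)$ when $j=2$.

Permuting indices and applying Lemma 4 proves part 1.

For part 2, the same construction needs only $j+2p\le5$, and then $c_1$ itself is Kähler. Taking $j=0$ gives $H$. The only case not yet covered is $E_1$ on $X_1$. For this take $j=2$ and $p=1$, and contract $E_4$, $H-E_1-E_3$ and $H-E_2-E_3$. These curves miss the real locus, and $H-E_1-E_2$ survives as the exceptional class. ∎

## 5. The upper bound

**Proposition 8.** *Let $\omega$ be a reduced class on $X_n$ with $\kappa>0$, or a symplectic class on $S^2\times S^2$. Let $A\ne0$. Then $\omega$ realizes $(A,\chi)$ for some $\chi\ge\chi_*$.*

*Proof.* We use induction on $b_2(X)$. Define $\mu$ as follows.

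| $X$ | $\mu$ |
|---|---|
| $X_n$, $n\ge3$ | $m_n$ |
| $X_2$ | $\min(m_2,\ \nu-m_1-m_2)$ |
| $X_1$ | $\min(m_1,\ (\nu-m_1)/2)$ |
| $X_0$ | $\nu/3$ |
| $S^2\times S^2$ | $\omega\cdot F/2$ |

For $0\le t<\mu$, the class $\omega-tc_1$ on $X_n$ is reduced. Its pairing with $c_1$ is positive, by (5) if $n\le8$, and because $c_1^2\le0$ if $n\ge9$. So it is a symplectic class. The same conclusion is clear on $S^2\times S^2$.

Put $\Theta=\omega-\mu c_1$. The defining inequalities leave four possibilities.

* **(a)** $\Theta$ is a reduced class on $\bar X=X_{n'}$ with $n'<n$, obtained by contracting $E_{n'+1},\dots,E_n$.
* **(b)** $\Theta$ is a symplectic class on $\bar X=S^2\times S^2$, obtained by contracting $H-E_1-E_2,E_3,\dots,E_n$.
* **(c)** $\Theta$ is a positive multiple of $F$, where $F$ is $H-E_1$ or the smaller factor.
* **(d)** $\Theta=0$.

In (a) and (b) we have $\Theta\cdot c_1>0$, for the same reasons as above. In those two cases write $A=\bar A+e_1+\dots+e_r$, where $\bar A\in H_2(\bar X;\mathbb Z_2)$ and the $e_i$ are some of the contracted classes.

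Recall the class $S$ from Section 3, which satisfies $\omega\cdot S<0$. It is admissible with $S^2=\chi_*-4$, except when $a=n+1$ and $k=1$. In that exception $S=-H-\sum E_i$, so $\Theta\cdot S\le0$.

**Case 1: $\Theta\cdot S>0$.** Then $(\omega-tc_1)\cdot S=0$ for some $t\in(0,\mu)$. By Lemma 5 with $l=0$, the class $\omega$ realizes $(A,\chi_*)$.

From now on assume $\Theta\cdot S\le0$.

**Case 2: (a) or (b) holds, and $\bar A\ne0$.** Let $\bar S$ be the image of $S$ in $\bar X$. Bars denote the data attached to $(\bar X,\Theta,\bar A)$.

In (a), we have $\bar a=\min(a,n'+1)$, $|\bar J|=|J|-r$ and $\bar S=\bar S_{k-2}$.

In (b), $\bar A\neq0$ means $a\le2$. Then $\bar\Phi=H-E_a$ and $\bar S\cdot\bar\Phi=1$. The class $S$ pairs to 0 or 1 with each contracted class, so $\bar S^2=S^2+r$.

If $\Theta\cdot\bar S<0$, then in both cases the definitions give $\bar\chi_*\ge\chi_*+r$. Induction and Lemma 4 give the result.

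If $\Theta\cdot\bar S=0$, we claim that $\bar S$ is admissible with $\bar S^2=\chi_*-4+r$. This is clear except in (a) with $a>n'$. There $k$ is odd, and
$$(k-2)\,\Theta\cdot H=\sum_{i\le n'}\Theta\cdot E_i\in[0,\,3\,\Theta\cdot H).$$
So $k=3$ and $\bar S=H-\sum_{i\le n'}E_i$, which proves the claim. Lemma 5 now shows that $\omega$ realizes $(A,\chi_*)$.

**Case 3: (c) holds, or (a) or (b) holds with $\bar A=0$.** In (c), $A\cdot F$ is even, since otherwise $S\cdot F=1$ and $\Theta\cdot S>0$. If $X=S^2\times S^2$, then $A=F$ and $\chi_*=0$, and Lemma 7 applies.

On $X_n$ we have $\Theta\cdot H>0$ and $\Theta\cdot E_a=0$. The class $A$ has one of two forms.

* $A=\sum_{i\in I}E_i$, with $\Theta\cdot E_i=0$ for $i\in I$. Put $r=|I|$. Then $\Theta\cdot S=(k-2)\,\Theta\cdot H$, so $k\le2$.
* $A=H+\sum_{i\in I}E_i$, with $1\in I$ and $\Theta\cdot(H-\sum_{i\in I}E_i)=0$. Put $r=|I|-1$. Then $\Theta\cdot S=(k-3)\,\Theta\cdot H$, so $k\le3$.

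In both forms $\chi_*\le4-r$. If $r\le1$, then $S_0$ or $S_1$, respectively, has positive area, and so $\chi_*\le-r$.

If $r\ge1$, then $A$ is the sum of $r$ disjoint exceptional classes orthogonal to $\Theta$. In the second form, one of them is $H-E_1-E_j$, where $j$ is the second element of $I$.

For $r\ge2$, apply Lemma 6. For $r\le1$ in (c), apply Lemma 7. For $r=1$ in (a) or (b), induction shows that $\Theta$ realizes some pair on $\bar X$. By Lemma 4, $\Theta$ realizes $(0,0)$, and then $\omega$ realizes $(A,-1)$.

**Case 4: $\omega=\mu c_1$.** On $S^2\times S^2$, use Lemma 7 for $B$ and $F$. For $B+F$, use Lemma 5 with the class $B-F$.

Otherwise $X=X_n$ with $n\le8$. Computing $k$ gives the following table. The last column lists $r$ disjoint exceptional classes whose sum is $A$.

| $A$ | upper bound for $\chi_*$ | exceptional classes |
|---|---|---|
| sum of $q$ classes $E_i$, with $2\le q\le6$ | $4-q$ | these $E_i$; $r=q$ |
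| sum of $q\ge7$ classes $E_i$ | $8-q$ | $2H$ minus five of them, and the rest; $r=q-4$ |
| $H$ plus $q\ge3$ classes $E_i$ | $5-q$ | $H$ minus two of them, and the rest; $r=q-1$ |

In each row $r\ge2$ and $\chi_*\le4-r$, so Lemma 6 applies with $\Theta=0$.

The remaining classes are $H$, with $\chi_*=1$; the classes $H-E_i$, with $\chi_*=0$; and the classes $E_i$ and $H-E_i-E_j$, with $\chi_*=-1$. For $n\le4$, use Lemma 7.

For $n\ge5$, Cremona transformations and permutations carry these classes to $2H-E_1-\dots-E_r$, with $r=3,4,5$ respectively. These transformations are induced by diffeomorphisms preserving $c_1$. So Lemma 6 applies again. ∎

**Proof of Theorems 2 and 3.** First, $\chi_*\le1$. Suppose instead that $\chi_*\ge2$. The condition $\omega\cdot S<0$ is open. So $\chi_*\geq 2$ also holds for a nearby class that satisfies the hypotheses of Proposition 8 and has rationally independent periods. The proposition then gives a Lagrangian sphere. Its integral class is nonzero and has zero area, which is impossible.

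Now take the Lagrangian given by Proposition 8. Its Euler characteristic is at least $\chi_*$. It is also congruent to $\chi_*$ modulo 4, by Audin's congruence, or by $L^2=-\chi(L)$ in the orientable case.

Joining with a small Lagrangian torus lowers $\chi$ by 4. So we obtain a Lagrangian $L$ in the class $A$ with $\chi(L)=\chi_*\le1$.

If $L$ were orientable, we would have $L^2\ge0$ and $\omega\cdot L=0$. Since $b^+=1$, this would force $[L]=0$. Hence $L$ is non-orientable of genus $h_*$, and $\eta(A)\le h_*$. Section 3 gives the reverse inequality in the stated cases. ∎

## References

[AE] N. Adaloglou, J. D. Evans, *Lagrangian Klein bottles in $S^2\times S^2$*, arXiv:2410.07782.

[AGM] D. Auroux, D. Gayet, J.-P. Mohsen, *Symplectic hypersurfaces in the complement of an isotropic submanifold*, Math. Ann. 321 (2001).

[Au] M. Audin, *Quelques remarques sur les surfaces lagrangiennes de Givental*, J. Geom. Phys. 7 (1990).

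[Ba] J. Batson, *Nonorientable four-ball genus can be arbitrarily large*, arXiv:1204.1985.

[BLW] M. S. Borman, T.-J. Li, W. Wu, *Spherical Lagrangians via ball packings and symplectic cutting*, Selecta Math. 20 (2014).

[DHL] B. Dai, C.-I Ho, T.-J. Li, *Non-orientable Lagrangian surfaces in rational 4-manifolds*, arXiv:1902.08901.

[DHN] X. Dai, B. Hao, S. Ning, *Geography of Klein bottle Luttinger surgery*, arXiv:2611.23681.

[Do] S. K. Donaldson, *Symplectic submanifolds and almost-complex geometry*, J. Differential Geom. 44 (1996).

[E1] J. D. Evans, *A Lagrangian Klein bottle you can't squeeze*, arXiv:2009.01546.

[E2] J. D. Evans, *Lectures on Lagrangian Torus Fibrations*, Cambridge University Press, 2023.

[Gi] A. Givental, *Lagrangian imbeddings of surfaces and unfolded Whitney umbrella*, Funct. Anal. Appl. 20 (1986).

[Go] R. Gompf, *A new construction of symplectic manifolds*, Ann. of Math. 142 (1995).

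[HM] J. Hicks, C. Y. Mak, *Some cute applications of Lagrangian cobordisms towards examples in quantitative symplectic geometry*, arXiv:2208.14498.

[KK] Y. Karshon, L. Kessler, *Distinguishing symplectic blowups of the complex projective plane*, arXiv:1407.5312.

[LL] T.-J. Li, A.-K. Liu, *Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$*, J. Differential Geom. 58 (2001).

[LRS] A. S. Levine, D. Ruberman, S. Strle, *Non-orientable surfaces in homology cobordisms*, arXiv:1310.8516.

[LU] T.-J. Li, M. Usher, *Symplectic forms and surfaces of negative square*, J. Symplectic Geom. 4 (2006).

[Mc] D. McDuff, *From symplectic deformation to isotopy*, in Topics in Symplectic 4-Manifolds, International Press, 1998.

[N] S. Nemirovski, *Homology class of a Lagrangian Klein bottle*, Izv. Math. 73 (2009).

[P] L. Polterovich, *The surgery of Lagrange submanifolds*, Geom. Funct. Anal. 1 (1991).

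[R] A. Rieser, *Lagrangian blow-ups, blow-downs, and applications to real packing*, J. Symplectic Geom. 12 (2014).

[Sh] V. Shevchishin, *Lagrangian embeddings of the Klein bottle and combinatorial properties of mapping class groups*, Izv. Math. 73 (2009).

[SS] V. Shevchishin, G. Smirnov, *Symplectic triangle inequality*, Proc. Amer. Math. Soc. 148 (2020).

[St] S. Strle, *Bounds on genus and geometric intersections from cylindrical end moduli spaces*, J. Differential Geom. 65 (2003); arXiv:math/0202178.
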